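\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}\newcommand\N{\mathbb N}\newcommand\Q{\mathbb Q}
\newcommand\cA{\mathcal A}\newcommand\cC{\mathcal C}\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}\newcommand\cH{\mathcal H}\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}\newcommand\cN{\mathcal N}\newcommand\cO{\mathcal O}
\newcommand\cZ{\mathcal Z}
\DeclareMathOperator\cd{cd}\DeclareMathOperator\lcd{lcd}\DeclareMathOperator\ord{ord}

\begin{document}

\title{Coherent sheaves on the complement\\ of an analytic subset of a Stein manifold}
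\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a closed analytic subset $Z$ of a Stein manifold $M$, I determine the largest degree in which a coherent analytic sheaf on $M\setminus Z$ can have cohomology. It is one less than the local cohomological dimension of $Z$. The singularities of $Z$ are arbitrary, and the sheaves are not required to extend across $Z$.

As a consequence, the cohomological $q$-completeness of $M\setminus Z$ is a local property along $Z$, and depends only on $\dim M$ and on the topological space $Z$. The proof uses differential operators with growth conditions instead of exhaustion functions.
\end{abstract}

\maketitle

\section*{Introduction}

For a complex space $X$, let $\cd(X)$ be the least $q\ge0$ such that $H^p(X,\cF)=0$ for all $p>q$ and all coherent analytic sheaves $\cF$ on $X$. The Stein spaces are those with $\cd=0$. I consider a closed analytic subset $Z$ of a Stein manifold $M$, and ask:

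\begin{question}
What is the value of $\cd(M\setminus Z)$?
\end{question}

The algebraic counterpart is classical. On a quasi-affine variety every coherent sheaf is a quotient of a free one, so only the structure sheaf matters (cf.\ \cite{ha}), and Ogus \cite{og} gave a topological formula. For the structure sheaf, Mebkhout's theorem \cite{me} carries the local theory over to complex manifolds. The obstacle is that analytic sheaves on $M\setminus Z$ \emph{need not extend} across $Z$. Already on $\C^2\setminus\{0\}$, the line bundle with transition function $\exp(1/xy)$ has no non-zero section.

The vanishing theorems which I know for such sheaves rest on convexity. If $Z$ is given by $r$ global equations, then $\cd(M\setminus Z)\le r-1$ (cf.\ \cite{ag}). Exhaustions with corners \cite{df,pe} lead to the bound $n-\lfloor n/c\rfloor$, where $n=\dim M$ and $c$ is the largest codimension of a component of $Z$. The closest earlier work is Col\c toiu's proof of Barth's conjecture \cite{co}, which treats the degree $n-1$ on the complement of a connected, positive dimensional subvariety of $\mathbb P^n$.

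This article answers the question for every $Z$. Let $\lcd(M,Z)$ be the largest $i$ for which the sheaf $\cH^i_{[Z]}(\cO_M)=\varinjlim_k\mathcal Ext^i(\cO_M/\mathcal I_Z^k,\cO_M)$ is non-zero.

\begin{thm}
Let $M$ be a connected Stein manifold and $\emptyset\ne Z\subsetneq M$ a closed analytic subset. Then
\[
\cd(M\setminus Z)=\lcd(M,Z)-1 .
\]
Moreover, $\cd(S\setminus g^{-1}Z)\le\lcd(M,Z)-1$ for every holomorphic map $g:S\to M$ from a Stein space.
\end{thm}

Theorem \ref{thm:main} gives further equivalent conditions. In particular, it solves the cohomological Levi problem for analytic complements: if $M\setminus Z$ is locally $q$-complete near each point of $Z$, then it is cohomologically $q$-complete. Together with \cite{rsw}, it yields the following (cf.\ section \ref{sct:top}).

\begin{thm}
The number $\dim M-\cd(M\setminus Z)$ is an invariant of the topological space $Z$. If $Z$ is a rational homology manifold of pure codimension $c$, then $\cd(M\setminus Z)=c-1$.
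\end{thm}

The smoothness of $M$ is used in an essential way. For singular ambient spaces I obtain only the inequality above.

Throughout, $\cD$ and $\cD^\infty$ are the sheaves of holomorphic differential operators of finite and of infinite order, and $\cO(*f)$ is the sheaf of meromorphic functions with poles along $\{f=0\}$. For standard facts about $\cD$-modules and Stein spaces, see \cite{bj} and \cite{fo}. The letter $C$ denotes positive constants, which may change from line to line.

\setcounter{section}{-1}
\section{Prologue: why growth conditions?}

Write $Z=\{f_1=\dots=f_r=0\}$ and $\ell:=f_1t_1+\dots+f_rt_r$. Following Jouanolou \cite{jo}, consider
\[
Y:=\{\ell=1\}\subset M\times\C^r .
\]
It is a Stein manifold, and a bundle of affine spaces over $M\setminus Z$. So every class in $H^p(M\setminus Z,\cF)$ is represented by a fibrewise closed form $\sum\omega_{\alpha,I}\,t^\alpha dt_I$, with coefficients in $\cF$. Integration over simplices in the fibres turns such forms into \v Cech cocycles, as in \cite{du}.

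The plan is to construct a null-homotopy of this integration map, in high degrees, which is $\cO$-linear and \emph{does not depend on $\cF$}. Since the forms are entire in $t$, the homotopy can be applied to them provided that its values on $t^\alpha dt_I$ grow at most exponentially with $|\alpha|$. There are two steps:
\begin{enumerate}
\item Solve meromorphic \v Cech equations with linear bounds on the poles and exponential bounds on the numerators.
\item Make infinitely many such solutions compatible with the relation $\ell=1$, without losing the bounds.
\end{enumerate}
The following known results are used.

\begin{theorem}\label{thm:known}
On a complex manifold, let $f$ be a holomorphic function which vanishes on no open set, and $Z$ a closed analytic subset.
\begin{enumerate}
\item[(i)] {\rm(Bernstein--Sato; cf.\ \cite{bj})} The $\cD$-module $\cO(*f)$ is coherent. Locally there are $P(s)\in\cD[s]$ and $0\ne b(s)\in\C[s]$ such that $P(s)f^{s+1}=b(s)f^s$.
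\item[(ii)] {\rm\cite{skk}} $\cD^\infty$ is faithfully flat over $\cD$.
\item[(iii)] {\rm\cite{me}} The natural maps $\cD^\infty\otimes_\cD\cH^i_{[Z]}(\cO)\to\cH^i_Z(\cO)$ and $\cD^\infty\otimes_\cD\cO(*f)\to j_*\cO$ are isomorphisms, where $j$ is the inclusion of $\{f\neq0\}$.
\end{enumerate}
\end{theorem}

\section{Tame families}\label{sct:tame}

In sections \ref{sct:tame} and \ref{sct:hom}, $M$ is a connected Stein open subset of $\C^n$, and $K\subset M$ is a holomorphically convex compact set.

\subsection{Division with bounds}

The continuity of the division of differential operators is due to Mebkhout and Narv\'aez-Macarro \cite{mn}. I prove the version needed here by the perturbation method of \cite{hn}.

Let $\cL$ be a left submodule of the stalk $\cD_0^l$, with basis $e_1,\dots,e_l$. Fix $\lambda_1,\dots,\lambda_n>0$ linearly independent over $\Q$, and put $L(\alpha):=\sum\lambda_k\alpha_k$. Order the pairs $(\beta,i)$ first by $|\beta|$, then lexicographically. The \emph{exponent} of $0\ne P=\sum a_{\beta,i}(x)\partial^\beta e_i$ is the triple $(\alpha,\beta,i)$, where $(\beta,i)$ is the largest pair with $a_{\beta,i}\ne0$, and $\alpha$ minimizes $L$ among the Taylor exponents of $a_{\beta,i}$.

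Left multiplication by $x^\gamma\partial^\delta$ adds $(\gamma,\delta)$ to the exponent. By Dickson's lemma, the set $E$ of exponents of elements of $\cL$ is a finite disjoint union of sets
\[
E_j\subset(\alpha_j,\beta_j,i_j)+\N^{2n},
\]
where $(\alpha_j,\beta_j,i_j)$ is the exponent of some $G_j\in\cL$. We scale $G_j$ so that the corresponding monomial has coefficient $1$. An element is \emph{reduced} if none of its monomials has its exponent in $E$. A reduced element of $\cL$ is zero.

We use the weighted $\ell^1$-norms defined on monomials by
\[
\|x^\alpha\partial^\beta e_i\|:=\rho^{L(\alpha)}\,|\beta|!\,R^{|\beta|}\,\theta^\beta\eta_i,\qquad\rho>0,\quad R,\theta_k,\eta_i\ge1 .
\]
For scalar operators the factor $\eta_i$ is omitted. The \emph{polydisc} of the norm is $\{|x_k|<\rho^{\lambda_k}\}$.

\begin{lemma}\label{lm:div}
For every sufficiently small $\rho$ there are $R,\theta,\eta$ and $C$ with the following property. Each $P\in\cD_0^l$ of finite norm can be written on the polydisc as
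\[
P=\sum_jQ_jG_j+N(P),\qquad\|Q_j\|\le C\|P\|,\quad\|N(P)\|\le2\|P\|,
\]
where $N(P)$ is reduced, and $Q_j$ and $N(P)$ have order at most $\ord P$.
\end{lemma}

Such norms will be called \emph{adapted}. Note that $N(P)$ is the unique reduced element of $P+\cL$. Hence it is linear in $P$, vanishes on $\cL$, and does not depend on the norm.

\begin{proof}
For a monomial $\mu$ with exponent $(\alpha_j+\gamma,\beta_j+\delta,i_j)\in E_j$, put $\Phi(\mu):=x^\gamma\partial^\delta G_j$. For the other monomials put $\Phi(\mu):=\mu$. If $G_j=\sum a_{\beta,i}\partial^\beta e_i$, then
\[
x^\gamma\partial^\delta G_j=\sum_{\beta,i}\ \sum_{\kappa\le\delta}\frac{\delta!}{(\delta-\kappa)!}\,x^\gamma\,\frac{\partial^\kappa a_{\beta,i}}{\kappa!}\,\partial^{\delta-\kappa+\beta}e_i .
\]
Since $|\beta|\le|\beta_j|$, we have $\frac{\delta!}{(\delta-\kappa)!}\,(|\delta|-|\kappa|+|\beta|)!\le(|\delta|+|\beta_j|)!$. So the norm of the term $(\beta,i,\kappa)$, divided by $\|\mu\|$, is at most
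\[
\Big\|\frac{\partial^\kappa a_{\beta,i}}{\kappa!}\Big\|\;\rho^{-L(\alpha_j)}\;R^{|\beta|-|\kappa|-|\beta_j|}\;\theta^{\beta-\kappa-\beta_j}\;\frac{\eta_i}{\eta_{i_j}} .
\]
This bound does not involve $\gamma,\delta$. We split $\Phi(\mu)-\mu$ into three parts.
\begin{itemize}
\item[--] The term $(\beta_j,i_j,0)$, with $\mu$ removed, contributes at most $\|a_{\beta_j,i_j}-x^{\alpha_j}\|\rho^{-L(\alpha_j)}$. This is less than $1/6$ for all small $\rho$.
\item[--] The other terms with $\kappa=0$ and $|\beta|=|\beta_j|$ are lexicographically smaller. Once $\rho$ is fixed, they contribute less than $1/6$ if $\theta_1\gg\dots\gg\theta_n\gg\eta_l\gg\dots\gg\eta_1$.
\item[--] The remaining terms carry negative powers of $R$, and $\|\partial^\kappa a_{\beta,i}/\kappa!\|\le C^{|\kappa|+1}$ by Cauchy's inequalities. They contribute less than $1/6$ if $R$ is then chosen large.
\end{itemize}
Thus $\|\Phi-\mathrm{id}\|\le1/2$ on the Banach space of the elements of order at most $\ord P$ and of finite norm. Write $\Phi^{-1}(P)=\sum c_\mu\mu$, of norm at most $2\|P\|$. Take $Q_j:=\sum c_\mu x^\gamma\partial^\delta$, summed over $E_j$, and let $N(P)$ be the part of $\Phi^{-1}(P)$ outside $E$.
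\end{proof}

\subsection{An exact functor}

\begin{definition}
An operator $P=\sum a_{\beta,i}\frac{\partial^\beta}{\beta!}e_i\in\cD^l(U)$ has \emph{size at most $s$} on $U$ if
\[
\ord P\le s\qquad\text{and}\qquad\sum_{\beta,i}\sup_U|a_{\beta,i}|\le e^s .
\]
Let $A$ be a countable set with a weight function $w:A\to\{1,2,\dots\}$. A family of operators $(P_a)_{a\in A}$ is \emph{tame} if every point has a neighbourhood on which $P_a$ has size at most $Cw(a)$, with $C$ independent of $a$.

A family of sections of a coherent $\cD$-module $\cM$ is \emph{tame} if it is locally the image of a tame family under a homomorphism $\cD^l\to\cM$. These families form a subsheaf $\cM^\flat\subset\prod_A\cM$, and we put $\cM\langle A\rangle:=\Gamma(K,\cM^\flat)$.
\end{definition}

By Leibniz' rule and Cauchy's inequalities, termwise products of tame families of operators are tame. Hence any local surjection $\cD^l\to\cM$ may be used in the definition.

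Call a coherent $\cD$-module \emph{good} if it is generated by finitely many sections on a neighbourhood of $K$. By \ref{thm:known}(i), $\cO(*f)$ is good. A coherent submodule of a good module is good: it inherits a good filtration, one term of which generates it near $K$, and Cartan's Theorem A applies to this term.

\begin{proposition}\label{prop:exact}
The functor $\cM\mapsto\cM\langle A\rangle$ is exact on good modules.
\end{proposition}

\begin{proof}
First we show that $\cM\mapsto\cM^\flat$ is exact. It clearly preserves injections and surjections. So we must see that a family in a coherent submodule $\cN\subset\cM$, which is tame in $\cM$, is tame in $\cN$.

Near a given point, write the family as $\varphi(P_a)$, with $\varphi:\cD^l\to\cM$ and $(P_a)$ tame. Apply lemma \ref{lm:div} to the stalk of $\varphi^{-1}(\cN)$, with a small polydisc. Cauchy's inequalities and $|\beta|!\le n^{|\beta|}\beta!$ give $\|P_a\|\le e^{Cw(a)}$. Therefore $P_a=\sum_jQ_{a,j}G_j$, where $Q_{a,j}$ has size at most $Cw(a)$ on the polydisc. As the $\varphi(G_j)$ are local sections of $\cN$, this proves the claim.

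Next, $H^i(K,\cD^\flat)=0$ for $i>0$. Indeed, a class is represented by a cocycle on a finite Stein covering of a Stein neighbourhood of $K$. After shrinking, we may assume that its members have size at most $Cw(a)$ everywhere. By Theorem B and the open mapping theorem, every bounded $\cO$-valued cocycle is, on a fixed relatively compact shrinking of the covering, the coboundary of a cochain whose supremum is at most a fixed multiple of that of the cocycle. Applying this to the coefficient of each $\partial^\beta/\beta!$, for each $a$, we get a tame primitive.

Finally, a good module fits near $K$ into a sequence $0\to\cN\to\cD^l\to\cM\to0$, with $\cN$ good. So $H^i(K,\cM^\flat)\cong H^{i+1}(K,\cN^\flat)$ for $i>0$. All sheaf cohomology of $K$ vanishes above degree $2n$, hence $H^i(K,\cM^\flat)=0$ for $i>0$.
\end{proof}

\subsection{Tame families of meromorphic functions}

\begin{proposition}\label{prop:mero}
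Let $0\neq f\in\cO(M)$. A family in $\cO(*f)$ is tame if and only if it is locally of the form $(h_a/f^{k_a})$, with $h_a$ holomorphic, $0\le k_a\le Cw(a)$ and $|h_a|\le e^{Cw(a)}$.
\end{proposition}

\begin{proof}
We work near a point, say the origin. By iterating \ref{thm:known}(i), we find $k_0$ and operators $P'_k$ such that
\[
P_k'\,\varepsilon=f^{-k},\qquad\ord P_k'\le Ck,\qquad\text{where }\varepsilon:=f^{-k_0}\text{ and }k\ge1 .
\]

$(\Rightarrow)$ The family is $(P_a\varepsilon)$, with $(P_a)$ tame. Put $k_a:=k_0+\ord P_a$ and $h_a:=f^{k_a}P_a\varepsilon$. In suitable linear coordinates there is a small polydisc $D'\times D''$, with $\dim D''=1$, such that $f$ has no zero on $\overline{D'}\times\partial D''$. On this set Cauchy's inequalities give $|h_a|\le e^{Cw(a)}$, and the maximum principle concludes.

$(\Leftarrow)$ Apply lemma \ref{lm:div} to the annihilator $\cL\subset\cD_0$ of $\varepsilon$. Then $N(P_k')\varepsilon=f^{-k}$ and $\ord N(P'_k)\le Ck$. So it is enough to find one adapted norm for which $\|N(P_k')\|\le e^{Ck}$.

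Recall that $\cD^\infty(V)$ is the Fr\'echet space of the series $\sum a_\beta\partial^\beta/\beta!$ such that $\sum a_\beta\xi^\beta$ is holomorphic on $V\times\C^n$. Let $(V_\nu)$ be a countable basis of neighbourhoods of $0$, and $F:=\cO(\{f\ne0\})$. Consider the Fr\'echet spaces
\[
F_\nu:=\big\{(u,P)\in F\times\cD^\infty(V_\nu)\ \big|\ P\varepsilon=u\text{ on }V_\nu\cap\{f\ne0\}\big\}.
\]
By the surjectivity in \ref{thm:known}(iii), their images cover $F$. The theorems of Baire and Banach imply that some projection $F_\nu\to F$ is surjective and open. Fix an adapted norm whose polydisc is relatively compact in $V_\nu$; it is continuous on $\cD^\infty(V_\nu)$. Every continuous seminorm of $F$ is at most $e^{Ck}$ on $f^{-k}$. Hence there are $P_k\in\cD^\infty(V_\nu)$ with
\[
P_k\,\varepsilon=f^{-k},\qquad\|P_k\|\le e^{Ck}.
\]

By the injectivity in \ref{thm:known}(iii), $P_k-P_k'=\sum_jQ_jG_j$ with $Q_j\in\cD^\infty(V)$, for some $V$ depending on $k$. Denote the truncation at order $m$ by a superscript $(m)$. As $m\to\infty$,
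\[
P_k^{(m)}-P_k'-\sum_jQ_j^{(m)}G_j\longrightarrow0\quad\text{in }\cD^\infty(V).
\]
Lemma \ref{lm:div}, for an adapted norm whose polydisc is relatively compact in $V$, shows that $N(P_k^{(m)})\to N(P_k')$ coefficient by coefficient. In the fixed norm we have $\|N(P_k^{(m)})\|\le2\|P_k\|$. Thus $\|N(P_k')\|\le2\|P_k\|$, by Fatou's lemma.
\end{proof}

\section{The homotopy}\label{sct:hom}

Let $Z=\{f_1=\dots=f_r=0\}$, with $0\ne f_i\in\cO(M)$, and assume that
\begin{equation}\label{eq:hyp}
\lcd(M,Z)\le q+1,\qquad q\ge0 .
\end{equation}
For $J\subset\{1,\dots,r\}$ put $f_J:=\prod_{i\in J}f_i$. Let $\cC^p:=\bigoplus_{|J|=p+1}\cO(*f_J)$ be the meromorphic \v Cech complex, $\delta$ its differential, and $\cZ^p\subset\cC^p$ the cocycles. All these $\cD$-modules are good. The cohomology sheaf in degree $p\ge1$ is $\cH^{p+1}_{[Z]}(\cO)$. So \eqref{eq:hyp} and proposition \ref{prop:exact} yield, for every weighted set $A$, the exact sequences
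\begin{equation}\label{eq:ses}
0\to\cZ^p\langle A\rangle\to\cC^p\langle A\rangle\xrightarrow{\ \delta\ }\cZ^{p+1}\langle A\rangle\to0,\qquad p\ge q .
\end{equation}

\subsection{Dividing cocycles}

\begin{lemma}\label{lm:koszul}
Let $p\ge q$, $(z_a)\in\cZ^p\langle A\rangle$, and let $0\le m_a\le w(a)$ be integers. Then there are $(z_{i,a})_a\in\cZ^p\langle A\rangle$, $1\le i\le r$, such that $z_a=\sum_if_i^{m_a}z_{i,a}$.
\end{lemma}

\begin{proof}
The multiplications by the families $(f_i^{m_a})_a$ are $r$ commuting endomorphisms of \eqref{eq:ses}. By proposition \ref{prop:mero}, the $i$-th one is invertible on $\cO(*f_J)\langle A\rangle$ when $i\in J$. Hence their Koszul complex on $\cC^p\langle A\rangle$ is exact. By descending induction, starting with $\cZ^r=0$, their Koszul complex on $\cZ^p\langle A\rangle$ is exact for all $p\ge q$. The vanishing of its $H_0$ is the statement.
\end{proof}

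Give $\N^r$ the weight $w(\alpha)=|\alpha|+1$. We identify a family $(v_\alpha)$ with the $\cO$-linear map $v$ on $\cO[t_1,\dots,t_r]$ such that $v(t^\alpha)=v_\alpha$. Recall that $\ell=\sum f_it_i$, and define
\[
(Tv)(g):=v(\ell g).
\]
The operator $T$ preserves tameness and commutes with $\delta$. The next statement is the core of the article.

\begin{proposition}\label{prop:T}
For $p\ge q$, the endomorphism $1-T$ of $\cZ^p\langle\N^r\rangle$ is surjective.
\end{proposition}

\begin{proof}
Given $y\in\cZ^p\langle\N^r\rangle$, we must solve
\begin{equation}\label{eq:v}
v(g)=v(\ell g)+y(g).
\end{equation}
Solving it one degree at a time would multiply the size by a constant at every step. Instead, we jump from degree $k$ to degree $\Lambda k$, for a large integer $\Lambda$.

\smallskip\noindent\emph{Step 1: division on a fixed open set.}
Choose a surjection $\varphi:\cD^l\to\cZ^p$ near $K$. Apply lemma \ref{lm:koszul} to the family $\varphi(\partial^\beta e_j/\beta!)$, indexed by the triples $(\beta,j,m)$, with weight $|\beta|+m+1$ and exponent $m$. By proposition \ref{prop:exact}, the resulting $r$ families, and also $y$, lift to $\cD^l$. Fix a relatively compact neighbourhood $U$ of $K$ on which all these identities hold, and on which the lifts have size at most a constant times their weight.

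Say that $z\in\cZ^p(U)$ has size at most $s$ if $z=\varphi(P)$, with $P$ of size at most $s$ on $U$. A linear combination $\sum c_\nu z_\nu$ of such sections, with $c_\nu\in\cO(U)$ and $\sum\sup_U|c_\nu|\le e^{s'}$, $s'\ge0$, has size at most $s+s'$. Expanding $P$ in the basis $\partial^\beta e_j/\beta!$, we obtain a constant $C_0\ge1$ such that, for all $m\ge1$:
\begin{equation}\label{eq:size}
z\text{ has size}\le s\quad\Longrightarrow\quad z=\sum_if_i^mz_i,\ \text{ with }z_i\text{ of size}\le C_0(s+m).
\end{equation}
The set $U$ is not shrunk any further.

\smallskip\noindent\emph{Step 2: division by $\ell^j$.}
Let $k'=k+j$, with $j\geq1$. Fix $i$ and put $\ell':=\ell-f_it_i$. Write a monomial of degree $k'$ as $t_i^b\,t'$, where $t'$ does not contain $t_i$, and define
\[
\psi_i(t_i^b\,t'):=f_i^{k'-b}\,t'\sum_{j\le c\le b}\binom bc\,\ell^{\,c-j}(-\ell')^{b-c}.
\]
This gives an $\cO(U)$-linear map from the forms of degree $k'$ to those of degree $k$. Since $f_it_i=\ell-\ell'$, the polynomial $f_i^{k'}h-\ell^j\psi_i(h)$ has degree less than $j$ in $t_i$, for every $h$. For $h=\ell^jg$ it is also divisible by $\ell^j$, and $f_i$ is not a zero divisor, so
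\begin{equation}\label{eq:psi}
\psi_i(\ell^jg)=f_i^{k'}g .
\end{equation}
The suprema of the coefficients of $\psi_i(t_i^b\,t')$ add up to at most $(2B)^{k'}$, where $B:=1+\sum_\nu\sup_U|f_\nu|$.

\smallskip\noindent\emph{Step 3: the recursion.}
Fix an integer $\Lambda\ge2C_0$. Put $v=0$ in degree $1$, and $v(1):=y(1)$. Suppose that $v$ is defined up to degree $k=\Lambda^\nu$, satisfies \eqref{eq:v} for $\deg g<k$, and has size at most $s_\nu$ on the monomials of degree $k$. Let $k':=\Lambda k$ and $j:=k'-k$. For $g$ of degree $k$, put
\[
u(g):=v(g)-\sum_{b=0}^{j-1}y(\ell^bg).
\]
On monomials, $u$ has size at most $s_\nu+Ck'$; here and below the constants are independent of $\nu$. By \eqref{eq:size}, $u=\sum_if_i^{k'}u_i$, where $u_i$ has size at most $C_0s_\nu+Ck'$ on monomials. In degree $k'$ we define
\[
v:=\sum_iu_i\circ\psi_i .
\]
Then \eqref{eq:psi} gives $v(\ell^jg)=u(g)$. In the degrees $k'-1,\dots,k+1$ we define $v$ successively by \eqref{eq:v}. For $g$ of degree $k$ it follows that
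\[
v(\ell g)+y(g)=v(\ell^jg)+\sum_{b=0}^{j-1}y(\ell^bg)=v(g).
\]
So \eqref{eq:v} holds for $\deg g<k'$.

By step 2 we may take $s_0=0$ and $s_{\nu+1}=C_0s_\nu+C_1\Lambda^{\nu+1}$, for a constant $C_1$. As $\Lambda\ge2C_0$, induction gives $s_\nu\le2C_1\Lambda^\nu$. For $k<|\alpha|\le k'$, the size of $v_\alpha$ is at most $s_{\nu+1}+Ck'\le C\Lambda|\alpha|$. Thus $v$ is tame.
\end{proof}

\begin{corollary}\label{cor:T}
Let $p>q$ and $z\in\cC^p\langle\N^r\rangle$, with $\delta z=0$ and $Tz=z$. Then $z=\delta u$ for some $u\in\cC^{p-1}\langle\N^r\rangle$ with $Tu=u$.
\end{corollary}

\begin{proof}
By \eqref{eq:ses}, $z=\delta u'$, and $(1-T)u'\in\cZ^{p-1}\langle\N^r\rangle$. Write this element as $(1-T)v$, with $v\in\cZ^{p-1}\langle\N^r\rangle$, and take $u:=u'-v$.
\end{proof}

\subsection{Integration over simplices}

Let $\Omega^p$ be the free $\cO$-module with basis $t^\alpha dt_I$, $|I|=p$, and let $d$ be the exterior derivative in the variables $t$.

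\begin{definition}
An $\cO$-linear map $\Omega^p\to\cC^{p'}$, defined near $K$, is \emph{admissible} if:
\begin{itemize}
\item[--] for each $I$, its values on the $t^\alpha dt_I$ form a tame family;
\item[--] it vanishes on $(1-\ell)\,\Omega^p+d\ell\wedge\Omega^{p-1}$.
\end{itemize}
\end{definition}

Composition with $d$ on the right, or with $\delta$ on the left, preserves admissibility.

Let $J=\{i_0<\dots<i_p\}$ and $f_J(x)\ne0$. Denote by $\sigma_J(x)\subset\C^r$ the oriented simplex whose vertices are the points $t_i=1/f_i(x)$ of the coordinate axes, $i\in J$. It lies in the hyperplane $\ell=1$. Define
\[
\Delta^p:\Omega^p\to\cC^p,\qquad(\Delta^p\omega)_J(x):=\int_{\sigma_J(x)}\omega .
\]
The function $\Delta^p(t^\alpha dt_I)_J$ is a constant of modulus at most $1$ times a monomial of degree $|\alpha|+p$ in the $1/f_i$, $i\in J$. So $\Delta^p$ is admissible, by proposition \ref{prop:mero}. Stokes' formula gives $\delta\Delta^p=\Delta^{p+1}d$.

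\begin{proposition}\label{prop:H}
There are admissible maps $\mathsf h^p:\Omega^p\to\cC^{p-1}$, for $p>q$, such that
\begin{equation}\label{eq:H}
\Delta^p=\delta\,\mathsf h^p+\mathsf h^{p+1}d .
\end{equation}
\end{proposition}

\begin{proof}
For $p\ge r$ take $\mathsf h^p=0$, and proceed by descending induction. The map $\Theta:=\Delta^p-\mathsf h^{p+1}d$ is admissible, and
\[
\delta\Theta=(\Delta^{p+1}-\delta\,\mathsf h^{p+1})d=\mathsf h^{p+2}dd=0 .
\]
For each $I$, corollary \ref{cor:T} applies to the family $\Theta(t^\alpha dt_I)$. We get a map $G:\Omega^p\to\cC^{p-1}$ with tame values, which vanishes on $(1-\ell)\Omega^p$ and satisfies $\delta G=\Theta$.

Let $\iota$ be the contraction with $\sum t_i\,\partial/\partial t_i$, and put
\[
\Pi\omega:=\iota(d\ell\wedge\omega)=\ell\omega-d\ell\wedge\iota\omega .
\]
The map $\Pi$ is $\cO[t]$-linear and vanishes on $d\ell\wedge\Omega^{p-1}$, so $\mathsf h^p:=G\,\Pi$ is admissible. Moreover $\delta\,\mathsf h^p=\Theta\,\Pi=\Theta$.
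\end{proof}

\section{The vanishing criterion}

\subsection{Vanishing over a compact set}

We keep the assumptions of section \ref{sct:hom}.

\begin{proposition}\label{prop:compact}
Let $S$ be a Stein space and $g:S\to M$ a holomorphic map with relatively compact image. Then $\cd(S\setminus g^{-1}Z)\le q$.
\end{proposition}

\begin{proof}
Take $K\supset g(S)$, and a neighbourhood $U$ of $K$ on which the conclusions of proposition \ref{prop:H} hold. We still write $f_i$ for $f_i\circ g$. Let $\cF$ be a coherent sheaf on $X:=S\setminus g^{-1}Z$. The sets $X_J:=\{f_J\ne0\}$ are Stein, so the \v Cech complex of the covering $(X_i)$ computes $H^\bullet(X,\cF)$.

The space $Y:=\{\ell=1\}\subset S\times\C^r$ is Stein, and $\pi:Y\to X$ is a trivial bundle with fibre $\C^{r-1}$ over each $X_i$. By the Poincar\'e lemma in the fibres, the sheaves
\[
\cA^p:=\pi_*\big(\Omega^p_{Y/X}\otimes\pi^*\cF\big)
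\]
form a resolution of $\cF$. They are acyclic on $X$, because $Y$ and the preimages of Stein open sets are Stein. Integration over the $\sigma_J$ is a morphism from $\cA^\bullet$ to the sheafified \v Cech complex of $\cF$, which is another acyclic resolution, and it induces the identity of $\cF$. Therefore every class in $H^p(X,\cF)$ is represented by a \v Cech cocycle $\Delta^p\omega$, with $\omega\in\cA^p(X)$ and $d\omega=0$.

Now we extend $\mathsf h^p$ to such forms. Let $V\subset X_J$ be Stein and open. By Theorem B on $V\times\C^r$, the space $\cA^p(V)$ consists of the entire forms
\[
\omega=\sum_{\alpha,I}\omega_{\alpha,I}\,t^\alpha dt_I,\qquad\omega_{\alpha,I}\in\cF(V),
\]
modulo the multiples of $1-\ell$ and of $d\ell$. Put
\[
(\mathsf h^p\omega)_J:=\sum_{\alpha,I}g^*\big(\mathsf h^p(t^\alpha dt_I)_J\big)\cdot\omega_{\alpha,I}\in\cF(V).
\]
In every continuous seminorm of the Fr\'echet space $\cF(V)$, the $\omega_{\alpha,I}$ decrease faster than any exponential. By proposition \ref{prop:mero}, the functions $\mathsf h^p(t^\alpha dt_I)_J$ grow at most exponentially on each compact subset of $U_J:=U\cap\{f_J\ne0\}$. The multiplication $\cO(U_J)\times\cF(V)\to\cF(V)$ is continuous, so the series converges and depends continuously on $\omega$.

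The polynomial forms are dense among the entire ones. Hence the sum vanishes on the multiples of $1-\ell$ and of $d\ell$, and \eqref{eq:H} remains valid. The construction commutes with restrictions. For a closed $\omega\in\cA^p(X)$ and $p>q$, we obtain $\Delta^p\omega=\delta(\mathsf h^p\omega)$.
\end{proof}

\subsection{Passing to the limit}

The homotopy depends on $K$, since the singularities of $Z$ may get worse at infinity. However, the previous proposition holds for \emph{all} $S$ and $\cF$, and this allows us to use Oka's graph construction.

\begin{proposition}\label{prop:global}
The inequality $\cd(S\setminus g^{-1}Z)\le q$ holds for every holomorphic map $g:S\to M$ from a Stein space.
\end{proposition}

\begin{proof}
Let $\cF$ be coherent on $X=S\setminus g^{-1}Z$, and $p>q$. Exhaust $S$ by analytic polyhedra $S_1\Subset S_2\Subset\dots$, and put $X^{(\nu)}:=X\cap S_\nu$. Let $B_\nu$ be the Fr\'echet space of the $(p-1)$-cocycles of $\cF$ on $X^{(\nu)}$, for the covering by the sets $\{f_i\ne0\}$. We claim that $B_{\nu+1}\to B_\nu$ has dense image.

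By definition, $S_\nu$ is open and closed in $h^{-1}(D)$, for some holomorphic map $h:S\to\C^N$, where $D$ is the unit polydisc. The graph of $h$ embeds $S_\nu$ as a closed subspace of $S_{\nu+1}\times D$. Let $\cF'$ be the pull-back of $\cF$ to $X^{(\nu+1)}\times D$, and let $\mathcal G$ be the kernel of the surjection from $\cF'$ onto its restriction to this subspace. The sheaf $\mathcal G$ is coherent, so $H^p(\mathcal G)=0$ by proposition \ref{prop:compact}.

By Theorem B, an element of $B_\nu$ lifts to a cochain of $\cF'$. Since $H^p(\mathcal G)=0$, it even lifts to a cocycle. Expand this cocycle in a Taylor series along $D$, and substitute $h$ in the partial sums. The results belong to $B_{\nu+1}$, and converge in $B_\nu$ to the given element. This proves the claim.

Let $z$ be a $p$-cocycle on $X$. By proposition \ref{prop:compact}, $z=\delta u_\nu$ on $X^{(\nu)}$, and $u_{\nu+1}-u_\nu\in B_\nu$. The claim and the Mittag-Leffler lemma for Fr\'echet spaces give $\varprojlim^1B_\nu=0$. So the $u_\nu$ can be corrected by elements of $B_\nu$ in such a way that they glue to a primitive of $z$.
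\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:main}
Let $M$ be a connected Stein manifold, $\emptyset\ne Z\subsetneq M$ a closed analytic subset, and $q\ge0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\lcd(M,Z)\le q+1$;
\item[(ii)] $\cd(S\setminus g^{-1}Z)\le q$, for every holomorphic map $g:S\to M$ from a Stein space;
\item[(iii)] $\cd(M\setminus Z)\le q$;
\item[(iv)] $H^p(M\setminus Z,\cO)=0$ for all $p>q$;
\item[(v)] every point of $Z$ has an open neighbourhood $W$ with $H^p(W\setminus Z,\cO)=0$ for all $p>q$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). Embed $M$ as a closed submanifold of an affine space. By the theorem of Docquier--Grauert, it has a connected Stein open neighbourhood $M'$ with a holomorphic retraction $\tau:M'\to M$, which we may assume to be a submersion. Put $Z':=\tau^{-1}Z$. Flat base change gives $\lcd(M',Z')=\lcd(M,Z)$. Like every analytic subset of a connected Stein manifold, $Z'$ is the zero set of finitely many functions. As $Z'\cap M=Z$, it remains to apply proposition \ref{prop:global} to $(M',Z')$.

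The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv)$\Rightarrow$(v) are trivial.

(v)$\Rightarrow$(i). Let $V\subset W$ be a coordinate ball. The completed tensor product with the nuclear space $\cO(V)$ preserves short exact sequences of Fr\'echet spaces. Applied to the \v Cech complex of a countable Stein covering of $W\setminus Z$, this gives
\[
H^p\big((W\setminus Z)\times V,\cO\big)=0,\qquad p>q .
\]
On a Stein manifold, a coherent sheaf whose stalks have a bounded number of generators is generated by finitely many sections \cite{kr}. So the structure sheaf of the diagonal $V\subset M\times V$ has a left resolution by free sheaves of finite rank. Restricting it to $(W\setminus Z)\times V$ and shifting degrees, we find $H^p(V\setminus Z,\cO)=0$ for $p>q$.

Letting $V$ shrink, we get $\cH^{p+1}_Z(\cO)=0$ for $p>q$. Now \ref{thm:known}(ii) and (iii) imply $\cH^{p+1}_{[Z]}(\cO)=0$.
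\end{proof}

Since $\lcd(M,Z)\ge1$, this proves the first theorem of the introduction. The statement about the Levi problem follows from (v)$\Rightarrow$(iii) and the vanishing theorem of \cite{ag}.

\section{Application: a topological formula}\label{sct:top}

Let $M$ and $Z$ be as in theorem \ref{thm:main}, and $n=\dim M$. The \emph{rectified rational homological depth} $d(Z)$ is the largest integer $d$ such that
\[
\dim_\C\big\{z\in Z\ \big|\ H^i(Z,Z\setminus\{z\};\Q)\ne0\big\}\le i-d\qquad\text{for all }i,
\]
where $\dim\emptyset=-\infty$. These sets are unions of Whitney strata, so their complex dimension is half of their topological dimension. Hence $d(Z)$ depends only on the topological space $Z$. Reichelt, Saito and Walther \cite{rsw}, extending \cite{og} to analytic subsets, proved that $\lcd(M,Z)=n-d(Z)$.

\begin{theorem}\label{thm:top}
One has $\cd(M\setminus Z)=n-1-d(Z)$. In particular:
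\begin{enumerate}
\item[(i)] Assume that $Z$ has pure codimension $c$, and is either a rational homology manifold or locally the zero set of $c$ functions. Then $\cd(M\setminus Z)=c-1$.
\item[(ii)] $\cd(M\setminus Z)\le n-3$ if and only if all the components of $Z$ have dimension at least two, and the link of every point of $Z$ is connected.
\end{enumerate}
\end{theorem}

\begin{proof}
The formula follows from theorem \ref{thm:main}.

(i) A rational homology manifold has $d(Z)=\dim Z$. If $Z$ is locally given by $c$ equations, then $\lcd(M,Z)=c$.

(ii) The condition to be tested is $d(Z)\ge2$. Along a stratum of dimension $s$, the group $H^i(Z,Z\setminus\{z\};\Q)$ vanishes for $i<2s$. It is non-zero for $i=2s$ exactly when the stratum is open in $Z$. So the strata with $s\ge2$ impose no condition, those with $s=1$ must not be open, and at the remaining points the groups must vanish for $i=0,1$. This is the stated condition.
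\end{proof}

For instance, (i) applies to the image of any proper injective holomorphic map from a connected complex manifold to $M$, however singular this image may be.

\begin{example}
The theorem cannot be deduced from $q$-completeness. Let $M$ be the space of symmetric $m\times m$ matrices, with $m\ge3$, and $Z\cong\C^m/\{\pm1\}$ the locus of rank at most one. Then $\cd(M\setminus Z)=n-m-1$ by (i).

The link of the vertex is $\mathbb{RP}^{2m-1}$, so Alexander duality gives $H_{2n-4}(M\setminus Z;\mathbb Z)=\mathbb Z/2$. (This torsion obstruction is classical for the Veronese surface.) A $q$-complete $n$-fold has the homotopy type of a complex of dimension at most $n+q-1$, which forces $q\ge n-2$. Thus the vanishing theorem of \cite{ag} gives at best $\cd(M\setminus Z)\le n-3$.
\end{example}

\end{document}
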